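\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{sas}{Standing Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ul}{\underline}

\title[Projections and ordered $K$-theory]{Projections and the range of ordered $K$-theory for simple C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

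\begin{document}

\begin{abstract}
We determine which monoids arise from the projections over a simple separable unital $C^*$-algebra: they are exactly the nonzero countable monoids that are conical and simple. We deduce that every countable simple ordered abelian group with order unit is the ordered $K_0$-group of a simple stably finite $C^*$-algebra. No unperforation, interpolation or divisibility is assumed. We give several examples, including simple projectionless algebras whose $2\times2$ matrices are properly infinite. The algebras that we construct are not nuclear.
\end{abstract}

\maketitle

\section*{Introduction}

The ordered $K_0$-group records how the projections over a $C^*$-algebra compare with one another. It has been a central invariant since Elliott's classification of AF algebras \cite{El76}. If $A$ is simple, separable, unital and stably finite, then $K_0(A)$ is a countable ordered group, and it is \emph{simple}: every nonzero positive element is an order unit. Elliott showed that each such group occurs provided that it is weakly unperforated \cite{El96}. Villadsen then found simple algebras for which weak unperforation fails \cite{Vi}. Elliott and Villadsen realised the cone $\{0,2,3,\dots\}$ in $\ZZ$ \cite{EV}, and Toms realised further cones in $\ZZ$ \cite{To}. These constructions use characteristic classes, and each is adapted to particular cones. To our knowledge it has remained open whether every countable simple ordered group occurs, even when the underlying group is $\ZZ$.

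The same question can be asked of the monoid $V(A)$ of Murray--von Neumann classes of projections, which also detects infiniteness and failure of cancellation. For simple algebras, examples show that much can happen. There may be no nontrivial projections \cite{Bl81}, and finite and infinite projections may coexist \cite{Ro}. A recent example of unstable behaviour in $K_1$ appears in \cite{To26}. In ring theory, Bergman and Dicks realised every conical monoid with order unit by adjoining isomorphisms between projective modules \cite{Be,BD}; see \cite{ABCPV} for the ongoing work on regular rings. Ara and Goodearl asked whether the corresponding universal $C^*$-algebras behave in the same way \cite{AG}, and R{\o}rdam and Villadsen had earlier computed the ordered $K_0$-groups of certain full free products \cite{RV}. Such algebras are typically far from simple, and passing to a simple quotient can create new projections and new equivalences.

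Our main contribution is to determine the range, among simple separable unital $C^*$-algebras $A$, of
\begin{enumerate}
\item\label{case.V} the invariant $(V(A),[1])$, and
\item\label{case.K} the invariant $(K_0(A),K_0(A)^+,[1])$ when $A$ is stably finite.
\end{enumerate}
In both cases the evident necessary conditions suffice. For \eqref{case.V} we obtain every countable simple conical monoid with a distinguished nonzero element. For \eqref{case.K} we obtain every countable simple ordered group with order unit. Our algebras are not exact, so the analogous problem for nuclear algebras is not settled here.

Part of our construction resembles an argument of Pask, Sierakowski and Sims on higher-rank graphs \cite[Theorem~4.4]{PSS}. They read a Cuntz--Krieger relation as an equivalence between direct sums of vertex projections, and calculate by substituting one side for the other inside larger sums. Cofinality of the graph then puts each vertex projection below a multiple of any other. We build an algebra out of equivalences of this kind, and show that substitution accounts for \emph{all} equivalences between sums of its vertex projections. Cofinality alone does not give simplicity \cite[Remark~4.3]{PSS}, so two more steps are needed. We embed the algebra in itself so that a given positive element dominates a small vertex projection, and is therefore full. We then pass to a subalgebra which retains the proof of fullness but omits the small projection.

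The paper is arranged as follows; see also Figure~\ref{overview}. Section~\ref{sec.back} fixes terminology and defines the algebra $L$ of a monoid. In Section~\ref{sec.vertex} we compare sums of vertex projections in $L$ (Proposition~\ref{vertex}). In Section~\ref{sec.small} we add small elements to the monoid (Lemma~\ref{enlarge}) and use them to make positive elements full (Proposition~\ref{pin}). In Section~\ref{sec.simple} we construct the subalgebras and prove the main result, Theorem~\ref{main}. Section~\ref{sec.cases} treats ordered groups (Corollary~\ref{groups}) and the infinite case (Corollary~\ref{infinite}), and ends with the difficulty that remains in the nuclear case.

\begin{figure}[ht]
\[
\begin{array}{ccccccl}
\CC=A_0&\subseteq&A_1&\subseteq&A_2&\subseteq\cdots\quad& A=\varinjlim A_k\text{ simple},\ V(A)\cong\sM\\
\cap&&\cap&&\cap\\
B_0&\subseteq&B_1&\subseteq&B_2&\subseteq\cdots\quad&\sM\subseteq\sN\subseteq V(B_k)
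\end{array}
\]
\caption{The construction. The monoid to be realised is $\sM$, and each $B_k$ is a corner of the algebra of a larger monoid $\sN$.}\label{overview}
\end{figure}

\section{Background}\label{sec.back}

In this section we recall the terminology for monoids and projections, and introduce the two universal constructions that we use. We refer to \cite{Bl} for standard facts from $K$-theory.

\begin{sas}
All monoids are commutative and countable. Unless we say otherwise, all $C^*$-algebras and Hilbert spaces are separable.
\end{sas}

\subsection{Monoids}
A monoid is \emph{conical} if $x+y=0$ implies $x=y=0$. We write $x\le y$ if $x+z=y$ for some $z$. A conical monoid is \emph{simple} if for all nonzero $x,y$ there is an $n$ with $y\le nx$. This plays the role of cofinality.

A submonoid $\sM\subseteq\sN$ is \emph{difference closed} if $x\in\sM$, $z\in\sN$ and $x+z\in\sM$ imply $z\in\sM$. This property of inclusions is transitive.

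\subsection{Projections and cokernels}
A \emph{projection over} $A$ is a projection in some $M_n(A)$. The Murray--von Neumann classes of these form a countable conical monoid $V(A)$. The functor $V$ preserves inductive limits, and the inclusion of a full corner induces isomorphisms on $V$ and $K_0$. For unital $A$, the group $K_0(A)$ is the Grothendieck group of $V(A)$, and $K_0(A)^+$ is the image of $V(A)$.

Let $p,q$ be projections over $A$ and let $\xi=q\xi p$ be a matrix over $A$. We call $\xi$ \emph{left invertible} if $\xi^*\xi$ is invertible in the corner determined by $p$. In that case we put
\[
\coker\xi:=[\,q-\xi(\xi^*\xi)^{-1}\xi^*\,]\in V(A).
\]
This is the class of the cokernel of the module map defined by $\xi$. Left invertibility and $\coker\xi$ are unchanged by small perturbations, by composition with invertible maps, and by taking the direct sum with an identity map.

\subsection{Adjoining an equivalence}
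Let $A$ be unital and let $p,q\in M_n(A)$ be nonzero projections. We write $A\langle p,q\rangle$ for the universal $C^*$-algebra generated by a unital image of $A$ and the entries of an $n\times n$ matrix $\sigma$ with $\sigma^*\sigma=p$ and $\sigma\sigma^*=q$.

We need the following consequence of Thomsen's exact sequence \cite[Theorem~2.7]{Th} (see also \cite[Theorem~5.1]{AG}). If $F$ is a common finite-dimensional subalgebra of separable $C^*$-algebras $D_1,D_2$, and $D_1*_FD_2$ is the full amalgamated free product, then
\begin{equation}\label{thomsen}
K_0(D_1)\oplus K_0(D_2)\to K_0(D_1*_FD_2)\quad\text{is surjective.}
\end{equation}
The first part of the next lemma is a standard argument; compare \cite{ADEL}.

\begin{lemma}\label{hnn}
Let $A\subseteq B$ be a unital inclusion, and let $p,q\in M_n(A)$ be nonzero projections. Then
\begin{enumerate}
\item\label{hnn.inj} the natural maps $A\to A\langle p,q\rangle\to B\langle p,q\rangle$ are injective; and
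\item\label{hnn.K} the map $K_0(A)\to K_0(A\langle p,q\rangle)$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{hnn.inj}. In a faithful representation of $A$ of infinite multiplicity, $p$ and $q$ have the same rank. So this representation extends to $A\langle p,q\rangle$, and the first map is injective.

Now let $\pi$ be a faithful unital representation of $A\langle p,q\rangle$ on $H$. By extending states we obtain a representation of $B$ on a space $H'\supseteq H$ whose restriction to $A$ contains $\pi|_A$ as the summand $H$. Enlarging $H'$, we may assume that $p$ and $q$ have infinite rank on $(H'\ominus H)^n$. Take the direct sum of $\pi(\sigma)$ with a partial isometry between these two ranges. This represents $B\langle p,q\rangle$ on $H'$, and the resulting representation of $A\langle p,q\rangle$ contains $\pi$.

\eqref{hnn.K}. In $M_{2n+1}(A)$, the projections $p\oplus0\oplus0$, $0\oplus q\oplus0$ and $1$ span an algebra $F\cong\CC^3$. Identify $F$ with the diagonal of $M_2(\CC)\oplus\CC$. The universal properties give
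\[
M_{2n+1}(A\langle p,q\rangle)\cong M_{2n+1}(A)*_F(M_2(\CC)\oplus\CC).
\]
Since projections in $F$ generate $K_0(M_2(\CC)\oplus\CC)$, the claim follows from \eqref{thomsen}.
\end{proof}

\subsection{The algebra of a monoid}\label{sec.L}
Let $\sN$ be a nonzero conical monoid, and call its nonzero elements \emph{vertices}. A \emph{graded space} is a finite-dimensional Hilbert space $X=\bigoplus_mX_m$ graded by the vertices. It has a dimension vector $\dim X:=(\dim X_m)_m$ and a \emph{value}
\[
|X|:=\sum_m(\dim X_m)\,m\in\sN .
\]
We define the value $|z|$ of a nonnegative dimension vector $z$ in the same way. We write $\ul m$ for the space $\CC$ placed in degree $m$. Fix a sequence $(P_j,Q_j)_{j\ge1}$ of pairs of nonzero graded spaces with $|P_j|=|Q_j|$, in which every such pair occurs infinitely often up to isomorphism.

Given projections $p_m$ and a homogeneous orthonormal basis of $X$ with degrees $m_1,\dots,m_r$, put $p_X:=\diag(p_{m_1},\dots,p_{m_r})$. Let $L$ be the universal $C^*$-algebra generated by mutually orthogonal projections $p_m$, one for each vertex, and the entries of rectangular matrices $\sigma_j$ satisfying
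\[
\sigma_j^*\sigma_j=p_{P_j}\qquad\text{and}\qquad\sigma_j\sigma_j^*=p_{Q_j}.
\]
This is a variant of the constructions in \cite{Be,AG}. When $Q_j$ is one-dimensional, $\sigma_j$ is a row of Cuntz--Krieger partial isometries, as in \cite{PSS}. The formula $|X|\mapsto[p_X]$ defines a homomorphism $\sN\to V(L)$.

An \emph{operator} $X\to Y$ is a matrix $\xi=p_Y\xi p_X$ over $L$. Each degree-preserving linear map $X\to Y$ defines an operator, which we call \emph{scalar}. An operator is \emph{polynomial} if it is a finite sum of composites of scalar operators and the operators $\sigma_j,\sigma_j^*$. The polynomial operators are dense. For operators with a common domain, $(\xi,\eta)$ denotes the column with entries $\xi$ and $\eta$.

For a family $H=(H_m)$ of Hilbert spaces put $X(H):=\bigoplus_mX_m\otimes H_m$. A nondegenerate representation of $L$ is the same thing as such a family together with arbitrary unitaries $P_j(H)\to Q_j(H)$. Taking every $H_m=\ell^2$ shows that every $p_m$ is nonzero.

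\section{Equivalence of sums of vertex projections.}\label{sec.vertex}

In this section $\sN$ and $L$ are as in Section~\ref{sec.L}. We show in Proposition~\ref{vertex} that $\sN$ is a difference closed submonoid of $V(L)$. This is a $C^*$-version of the part of Bergman's theory \cite{Be} that we need. The proof rests on three lemmas. The first is the usual linearisation of a polynomial, as in \cite{AB}.

\begin{lemma}\label{linear}
Let $\xi\colon X\to Y$ be a left invertible polynomial operator. There are a graded space $R$, integers $n_j\ge0$, almost all zero, and scalar operators
\[
\alpha\colon R\to X,\quad\beta\colon R\to Y,\quad f_j\colon R\to\CC^{n_j}\otimes P_j,\quad g_j\colon R\to\CC^{n_j}\otimes Q_j
\]
such that, with $\partial:=\big((1\otimes\sigma_j)f_j-g_j\big)_j$,
\begin{enumerate}
\item $(\alpha,\partial)$ is invertible; and
\item $(\beta,\partial)$ is left invertible, and $\coker(\beta,\partial)=\coker\xi$.
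\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi$ as a sum of monomials and name the partial products. We obtain operators $y_k\colon X\to R^k$ for $0\le k\le r$, with $R^0=X$ and $y_0=1$, such that each later $y_k$ has one of the forms
\[
\sigma_jc_k(y_0,\dots,y_{k-1})\qquad\text{or}\qquad\sigma_j^*c_k(y_0,\dots,y_{k-1}),
\]
and $\xi=\beta(y_0,\dots,y_r)$. Here $j$ depends on $k$, and $c_k$ and $\beta$ are scalar. Put $R:=\bigoplus_kR^k$, with coordinate maps $\pi_k$. Put $\alpha:=\pi_0$, and regard $c_k$ as defined on $R$.

Let $n_j$ count the steps that use $\sigma_j$ or $\sigma_j^*$. Such a step $k$ contributes one component to $f_j$ and one to $g_j$. These are respectively $c_k$ and $\pi_k$ if it uses $\sigma_j$, and $\pi_k$ and $c_k$ if it uses $\sigma_j^*$. With its rows ordered by $k$, the operator $(\alpha,\partial)$ is triangular, and each diagonal entry is $1$, $-1$ or some $\sigma_j$. So it is invertible.

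The column $y:=(y_0,\dots,y_r)$ satisfies $\alpha y=1$, $\partial y=0$ and $\beta y=\xi$. Hence, for some operator $b$,
\[
(\beta,\partial)(\alpha,\partial)^{-1}=\begin{pmatrix}\xi&b\\0&1\end{pmatrix}=\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}\xi&0\\0&1\end{pmatrix}.\qedhere
\]
\end{proof}

We keep this notation in the next two lemmas. For a family $h=(h_j)$ of self-adjoint matrices $h_j\in M_{n_j}(\CC)$, define a scalar operator on $R$ by
\[
\Theta(h):=\sum_j\big(f_j^*(h_j\otimes1)f_j-g_j^*(h_j\otimes1)g_j\big).
\]
We write $T>0$ to mean that $T$ is positive and invertible. The following separation argument is the $S$-procedure of control theory \cite{MT}. Building unitaries from equal Gram matrices is also the idea behind \cite{HMP}.

\begin{lemma}\label{positive}
Let $\gamma\colon R\to U$ be a scalar operator such that $(\gamma,\partial)$ is left invertible. Then $\gamma^*\gamma+\Theta(h)>0$ for some $h$ with every $h_j$ invertible.
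\end{lemma}

\begin{proof}
The inequality is an open condition on $h$, so we may ignore invertibility of the $h_j$. Suppose that no $h$ satisfies it. In the finite-dimensional algebra of scalar operators on $R$, separate the affine space of all $\gamma^*\gamma+\Theta(h)$ from the open cone of positive invertible elements. This gives a nonzero positive functional $\omega$ with $\omega(\gamma^*\gamma)=0$ and $\omega(\Theta(h))=0$ for all $h$.

Put $H_m:=\ell^2$ for every $m$. Then $\omega$ is the vector functional of some nonzero $\zeta\in R(H)$, and $\gamma\zeta=0$. Since $\omega\circ\Theta=0$, the $n_j$ components of $f_j\zeta$ in $P_j(H)$ have the same Gram matrix as the $n_j$ components of $g_j\zeta$ in $Q_j(H)$. Both spaces are infinite-dimensional, so some unitary $P_j(H)\to Q_j(H)$ carries the first list of vectors to the second. These unitaries define a representation of $L$ in which $(\gamma,\partial)\zeta=0$. This contradicts left invertibility.
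\end{proof}

Let $E_j^+$ and $E_j^-$ be the positive and negative spectral subspaces of $h_j$, and put
\[
S(h):=\bigoplus_j\,(E_j^+\otimes P_j)\oplus(E_j^-\otimes Q_j).
\]

\begin{lemma}\label{inertia}
Let $\gamma\colon R\to U$ be scalar, and suppose that $\gamma^*\gamma+\Theta(h)>0$. Then
\begin{enumerate}
\item\label{in.pos} there is a graded space $Z$ with $\dim Z=\dim U+\dim S(h)-\dim R$; and
\item\label{in.coker} if every $h_j$ is invertible, then $(\gamma,\partial)$ is left invertible with cokernel $[p_Z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{in.pos}. Let $k_j^\pm\colon\CC^{n_j}\to E_j^\pm$ be the square roots of the positive and negative parts of $h_j$. Define scalar operators
\[
\rho:=\big((k_j^+\otimes1)f_j,\ (k_j^-\otimes1)g_j\big)_j,\qquad\rho':=\big((k_j^+\otimes1)g_j,\ (k_j^-\otimes1)f_j\big)_j.
\]
Then $\Theta(h)=\rho^*\rho-\rho'^*\rho'$. So $\eta:=(\gamma,\rho)\colon R\to U\oplus S(h)$ satisfies $\eta^*\eta-\rho'^*\rho'>0$. In particular $\eta$ is injective. Take $Z$ to be the orthogonal complement of its range.

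\eqref{in.coker}. The same inequality gives $\rho'=\kappa\eta$ for a scalar operator $\kappa$ with $\|\kappa\|<1$. The operator $\Delta:=\bigoplus_j(1\otimes\sigma_j^*)\oplus(1\otimes\sigma_j)$ is a unitary from the codomain of $\rho'$ onto $S(h)$. We have
\[
\rho-\Delta\rho'=T\partial,\qquad\text{where } T:=\bigoplus_j\,(k_j^+\otimes\sigma_j^*,\ -k_j^-\otimes1).
\]
As $h_j$ is invertible, so is $(k_j^+,k_j^-)$. Hence $T$ is invertible. Regarding $\Delta$ as an isometry into $U\oplus S(h)$, we get
\[
(1\oplus T)(\gamma,\partial)=(1-\Delta\kappa)\eta .
\]
Since $\|\Delta\kappa\|<1$, it follows that $(\gamma,\partial)$ is left invertible with $\coker(\gamma,\partial)=\coker\eta=[p_Z]$.
\end{proof}

\begin{prop}\label{vertex}
The homomorphism $\sN\to V(L)$ is injective, and its image is difference closed.
\end{prop}

\begin{proof}
We claim that for each left invertible operator $\xi\colon X\to Y$ there is a graded space $Z$ with
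\begin{equation}\label{claim}
\coker\xi=[p_Z]\qquad\text{and}\qquad|X|+|Z|=|Y|.
\end{equation}
This suffices. Indeed, if $[p_X]+z=[p_Y]$ in $V(L)$, then $z$ is the cokernel of an isometry $X\to Y$, and so $z=[p_Z]$. If moreover $z=0$, then $Z=0$ and $|X|=|Y|$.

To prove the claim we may assume that $X\ne0$ and, after a small perturbation, that $\xi$ is polynomial. Apply Lemma~\ref{linear}. By Lemma~\ref{positive} there are families $h^0,h^1$ of invertible matrices with $\alpha^*\alpha+\Theta(h^0)>0$ and $\beta^*\beta+\Theta(h^1)>0$. Since $(\alpha,\partial)$ has zero cokernel, Lemma~\ref{inertia} gives
\begin{align*}
\dim X+\dim S(h^0)-\dim R&=0,\\
\dim Y+\dim S(h^1)-\dim R&=\dim Z,
\end{align*}
where $[p_Z]=\coker\xi$.

Put $h^t:=(1-t)h^0+th^1$. Then $\alpha^*\alpha+\beta^*\beta+\Theta(h^t)>0$ for all $t\in[0,1]$. By Lemma~\ref{inertia}\eqref{in.pos} with $\gamma=(\alpha,\beta)$, the vector
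\[
z(t):=\dim X+\dim Y+\dim S(h^t)-\dim R
\]
is nonnegative for \emph{every} $t$. Also $z(0)=\dim Y$ and $z(1)=\dim X+\dim Z$.

The polynomial $\prod_j\det h_j^t$ has finitely many zeros in $[0,1]$, none at an endpoint, and $z$ is locally constant away from them. Let $t_0$ be a zero, and put $d_j:=\dim\ker h_j^{t_0}$. For $t\ne t_0$ close to $t_0$, continuity of the eigenvalues gives integers $a_j,b_j\ge0$ with $a_j+b_j=d_j$ and
\[
z(t)=z(t_0)+\sum_j(a_j\dim P_j+b_j\dim Q_j).
\]
Since $z(t_0)\ge0$ and $|P_j|=|Q_j|$, we obtain $|z(t)|=|z(t_0)|+\sum_jd_j|P_j|$ on both sides of $t_0$. Hence $|z(0)|=|z(1)|$, which proves \eqref{claim}.
\end{proof}

\begin{example}
Each zero $t_0$ in this proof performs substitutions of the kind used in \cite{PSS}. Suppose that $P_j=\ul a\oplus\ul b$ and $Q_j=\ul a$, which is the relation given by a loop with an entrance. Let $\xi$ be the first entry of $\sigma_j$. Then $R=\ul a\oplus\ul a$ and $\Theta(h)=\diag(h,-h)$, and we can take $h^0=-\frac12$ and $h^1=\frac12$. The vector $z(t)$ takes the successive values $\dim Q_j$, $0$ and $\dim P_j$, and $Z=\ul b$.
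\end{example}

\section{Small vertices and full elements.}\label{sec.small}

In this section and the next we fix a simple conical monoid $\sM$ and a nonzero element $u\in\sM$. We first enlarge $\sM$ so that many copies of a small element can be removed from both sides of a relation. In Proposition~\ref{pin} we use this room to make a given positive element full.

\begin{defn}\label{parts}
A conical monoid $\sN$ \emph{has small parts} if the following holds for each finite set $F$ of nonzero elements and each $\ell\in\NN$. Let $\langle F\rangle$ be the set of nonempty sums of elements of $F$. Then there are nonzero elements $e$ and $m^{(i)}$ of $\sN$, for $m\in\langle F\rangle$ and $0\le i\le\ell$, such that
\[
m^{(0)}=m,\qquad m^{(i+1)}+e=m^{(i)},\qquad m_1^{(i_1)}+m_2^{(i_2)}=(m_1+m_2)^{(i_1+i_2)}
\]
whenever all superscripts are at most $\ell$.
\end{defn}

Thus $m^{(i)}$ is a consistent choice of ``$m-ie$''. The next lemma is in the spirit of Wehrung's embedding theorems for simple monoids \cite{We}, and its first step is a pushout of the kind used there.

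\begin{lemma}\label{enlarge}
There is a simple conical monoid $\sN$ with small parts which contains $\sM$ as a difference closed submonoid, and in which every element has a positive multiple in $\sM$.
\end{lemma}

\begin{proof}
Call $\sM\subseteq\sM'$ a \emph{root extension} if $\sM'$ is conical and there is a homomorphism $\deg\colon\sM'\to\ZZ/n\ZZ$, for some $n\ge1$, with $\sM=\deg^{-1}(0)$. Then $\sM$ is difference closed in $\sM'$. Also $nx\in\sM\setminus\{0\}$ for each nonzero $x\in\sM'$, so $\sM'$ is simple.

We first show that nonzero $a,b\in\sM$ have a common nonzero lower bound in a root extension. Choose $n\ge2$ and $c\ne0$ with $a+c=nb$. The monoid $\Sigma:=\{(i,j)\in\NN^2:i\equiv j\bmod n\}$ is generated by $(n,0)$, $(1,1)$ and $(0,n)$, subject only to the relation $(n,0)+(0,n)=n(1,1)$. So there is a homomorphism $\varphi\colon\Sigma\to\sM$ sending these generators to $a$, $b$ and $c$. Let $\sM'$ be the quotient of $\sM\oplus\NN^2$ by the congruence generated by the moves
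\[
(x+\varphi(s),w)\leftrightarrow(x,w+s),\qquad s\in\Sigma .
\]
The moves preserve $\deg(x,(i,j)):=i-j\bmod n$. In degree zero they also preserve $x+\varphi(w)$, so the degree zero part of $\sM'$ is $\sM$. As $\varphi(s)\ne0$ for $s\ne0$, the zero element is congruent only to itself, and $\sM'$ is conical. The class of $(0,(1,0))$ lies below both $a$ and $b$.

Now fix $F\subseteq\sM\setminus\{0\}$ finite and $\ell\in\NN$. After finitely many root extensions we may assume that $F$ has a nonzero lower bound $a$ in $\sM$. Take $n>\ell$. Declare $(x,i)$ and $(x',i')$ in $\sM\oplus\NN$ equivalent if
\[
i\equiv i'\bmod n\qquad\text{and}\qquad x+\lceil i/n\rceil a=x'+\lceil i'/n\rceil a.
\]
This relation is preserved by adding $(y,0)$ or $(0,1)$, so it is a congruence. Zero is congruent only to itself, and the quotient is a root extension of $\sM$ with $\deg[x,i]:=i\bmod n$. Put $e:=[0,1]$. For $m\in\langle F\rangle$ write $m=x+a$, and put $m^{(i)}:=[x,n-i]$. The first two identities of Definition~\ref{parts} are immediate. The third holds because $\lceil(2n-i_1-i_2)/n\rceil=2$ when $i_1+i_2\le\ell$.

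Finally, iterate these constructions. Each stage presents countably many pairs $(F,\ell)$, so we can arrange that each pair is treated at some later stage. The union is the required monoid $\sN$.
\end{proof}

From now on we fix such an $\sN$, and $L$ is its algebra. Since $\sN$ is simple, each $p_m$ is subequivalent to a multiple of $p_u$. So $p_u$ is full, and $V(p_uLp_u)=V(L)$.

\begin{defn}
A \emph{host} is a $C^*$-algebra $B$ with a specified isomorphism onto $p_uLp_u$. Using Proposition~\ref{vertex} we regard $\sN$ as a submonoid of $V(B)$. An \emph{extension of hosts} is a unital embedding $B\subseteq B'$ whose induced map on $V$ fixes every element of $\sN$.
\end{defn}

For each host $B$ we have $[1]=u$, and $\sM$ is difference closed in $V(B)$.

\begin{lemma}\label{host}
Let $B$ be a host, and let $p,q\in M_n(B)$ be projections with $[p]=[q]=m\in\sN\setminus\{0\}$. Then $B\subseteq B\langle p,q\rangle$ is an extension of hosts.
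\end{lemma}

\begin{proof}
Take $B=p_uLp_u$. Define $L'$ in the same way as $L$, but with one more pair $(\ul m,\ul m)$, and let $w$ be the additional generator. Reindexing the pairs gives an isomorphism $L'\cong L$ fixing all vertex projections, so $p_uL'p_u$ is a host. Choose columns $a,b$ over $L$ with $a^*a=b^*b=p_m$, $aa^*=p$ and $bb^*=q$. The natural map $B\to p_uL'p_u$ fixes $\sN$, and it extends to $B\langle p,q\rangle$ by $\sigma\mapsto bwa^*$. We show that this extension is an isomorphism.

The algebra $p_uL'p_u$ is the closed span of products of elements of $L$ and copies of $w,w^*$ which begin and end with $p_u$. Substituting $w=b^*(bwa^*)a$ turns such a product into a product of matrices over $B$ and copies of $bwa^*$ and its adjoint. So the map is surjective.

Given a unital representation of $B\langle p,q\rangle$ on $H$, let $L$ act on $Lp_u\otimes_BH$, where the range of $p_u$ is $H$. Letting $w$ act as $b^*\sigma a$ extends this action to $L'$, and $bwa^*$ then acts as $\sigma$. So every such representation factors through $p_uL'p_u$, and the map is injective.
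\end{proof}

The next proof copies a finite-dimensional piece of a representation onto copies of a small vertex. It combines Choi's compression argument for free groups \cite{Ch} with Goodearl's use of point evaluations to obtain simplicity \cite{Go}.

\begin{prop}\label{pin}
Let $B$ be a host and let $x\in B$ be positive with $\|x\|=1$. There are an extension of hosts $B\subseteq B'$ and a projection $q\in B'$ such that $[q]\in\sN\setminus\{0\}$ and $qxq\ge\frac12q$.
\end{prop}

\begin{proof}
Take $B=p_uLp_u$, and fix a faithful representation of $L$, given by spaces $H=(H_m)$ and unitaries $U_j\colon P_j(H)\to Q_j(H)$. Choose a unit vector $\zeta\in H_u$ with $\langle x\zeta,\zeta\rangle>\frac34$, and a polynomial operator $y\in B$ with $\|x-y\|<\frac18$.

Compute $y\zeta$ one monomial at a time. Let $D_j\subseteq P_j(H)$ be the span of the vectors to which $U_j$ is applied in this computation, together with those produced by applying $U_j^*$. Each $D_j$ is finite-dimensional, and $J:=\{j:D_j\ne0\}$ is finite. Choose finite-dimensional subspaces $K_m\subseteq H_m$, almost all zero, such that
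\[
\zeta\in K_u,\qquad D_j\subseteq P_j(K),\qquad U_jD_j\subseteq Q_j(K).
\]
Let $F$ consist of the $m$ with $K_m\ne0$ and the degrees occurring in $P_j$ or $Q_j$ for $j\in J$. Let $\ell$ bound the dimensions of all the $K_m$, and of $P_j(K)$ and $Q_j(K)$ for $j\in J$. Take $e$ and $m^{(i)}$ as in Definition~\ref{parts}. Put $m':=m^{(\dim K_m)}$ for $m\in F$, and $m':=m$ otherwise. The graded space
\[
W^m:=(K_m\otimes\ul e)\oplus\ul{m'}
\]
has value $m$. So for each graded space $X$, the graded space $X(W):=\bigoplus_mX_m\otimes W^m$ has value $|X|$. It contains $X(K)\otimes\ul e$.

Put $P_j':=P_j(W)\ominus(D_j\otimes\ul e)$ and $Q_j':=Q_j(W)\ominus(U_jD_j\otimes\ul e)$. These are nonzero, and we claim that they have the same value. For $j\notin J$ this is clear. For $j\in J$, Definition~\ref{parts} gives
\[
|P_j'|=|P_j|^{(\dim P_j(K))}+(\dim P_j(K)-\dim D_j)\,e=|P_j|^{(\dim D_j)},
\]
and likewise $|Q_j'|=|Q_j|^{(\dim D_j)}$. This proves the claim. We can therefore choose an injective map $j\mapsto j'$ and identify $(P_j',Q_j')$ with $(P_{j'},Q_{j'})$. Define unitary operators
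\[
\tau_j:=(U_j|_{D_j}\otimes1)\oplus\sigma_{j'}\colon P_j(W)\to Q_j(W),
\]
in which the first summand is scalar.

By the universal property there is a homomorphism $\theta\colon L\to L\otimes\mathcal K$ sending the $p_m$ to mutually orthogonal copies of the $p_{W^m}$, and $\sigma_j$ to $\tau_j$. It maps $B$ unitally into the algebra $B'$ of operators on $W^u$. Since $p_{W^u}$ is equivalent to $p_u$, the algebra $B'$ is a host. Since $|W^m|=m$, the map $\theta$ fixes $\sN$.

To see that $\theta$ is injective, put $H_m':=\ell^2$ for all $m$. Embed $H_m$ with infinite codimension in the summand $\ul{m'}(H')$ of $W^m(H')$. Then $P_j(H)\subseteq P_j'(H')$ and $Q_j(H)\subseteq Q_j'(H')$, both with infinite codimension. Represent $L$ on $H'$ by letting each $\sigma_{j'}$ act as a unitary extending $U_j$, and the remaining generators as arbitrary unitaries. Composing with $\theta$ gives a representation that contains our faithful representation on $H$.

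Finally, each vector $\eta\in X(K)$ defines a scalar operator $\eta\otimes1\colon\ul e\to X(W)$. This assignment commutes with scalar operators, and $\tau_j(\eta\otimes1)=U_j\eta\otimes1$ for $\eta\in D_j$. By the choice of the $D_j$, the isometry $v:=\zeta\otimes1$ therefore satisfies $\theta(y)v=y\zeta\otimes1$. So $v^*\theta(y)v=\langle y\zeta,\zeta\rangle p_e$, and hence
\[
\|v^*\theta(x)v-\langle x\zeta,\zeta\rangle p_e\|<\tfrac14 .
\]
Thus $v^*\theta(x)v\ge\frac12p_e$. The projection $q:=vv^*$ has class $e$ and is as required.
\end{proof}

\section{Simple subalgebras with prescribed projections.}\label{sec.simple}

In this section we prove Theorem~\ref{main}. The class of the projection $q$ in Proposition~\ref{pin} will usually lie outside $\sM$, so $q$ must be kept out of the algebra that we build. Instead we adjoin a subprojection of a multiple of $q$, placed in general position. The next lemma shows that this adds just one generator to $K_0$. Its point is that $q$ need not be a projection over $A$. The proof uses a universal property for completely positive maps, similar to that in \cite{KW}.

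\begin{lemma}\label{generic}
Let $A\subseteq B$ be a unital inclusion, and let $r_0\le q$ be projections in $M_n(B)$ with $0\ne r_0\ne q$. Let $\sigma$ be the generating matrix of $B\langle q,q\rangle$, and put $r:=\sigma r_0\sigma^*$. Let $A'$ be the $C^*$-algebra generated by $A$ and the entries of $r$. Then $K_0(A')$ is generated by $[r]$ and the image of $K_0(A)$.
\end{lemma}

\begin{proof}
Let $\widetilde B$ be generated by $B$ and the entries of $r$. We first prove:
\begin{itemize}
\item[$(*)$] If $\pi$ is a unital representation of $B$ on $H$ and $E\le\pi(q)$ is a projection on $H^n$, then $\pi$ extends to a representation of $\widetilde B$ on $H$ with $r\mapsto E$.
\end{itemize}
Let $\pi_1$ be a faithful unital representation of $B$ of infinite multiplicity. The projections $(\pi\oplus\pi_1)(r_0)$ and $E\oplus\pi_1(r_0)$ have infinite rank, and so do their complements in $(\pi\oplus\pi_1)(q)$. Hence $\pi\oplus\pi_1$ extends to $B\langle q,q\rangle$ with $r\mapsto E\oplus\pi_1(r_0)$. The subspace $H$ is invariant under $\widetilde B$, which proves $(*)$.

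Applying $(*)$ with $\pi$ faithful and $E=0$ gives a retraction $A'\to A$. Its kernel is the ideal $I$ generated by the entries of $r$, because $A'=A+I$. So the images of $K_0(A)$ and $K_0(I)$ generate $K_0(A')$. The algebra $C:=rM_n(A')r$ is a full corner of $M_n(I)$. It therefore suffices to show that $[r]$ generates $K_0(C)$.

As $M_n(A)$ and $r$ generate $M_n(A')$, the elements $rar$ with $a\in M_n(A)$ generate $C$. Represent $rM_n(\widetilde B)r$ faithfully and unitally on a space $K$, and choose a state $\omega$ of $M_n(B)$ with $\omega(q)=1$. For $t\in[0,1]$, the formula
\[
\psi_t(b):=(1-t)\,rbr+t\,\omega(b)\,r
\]
defines a unital completely positive map from $M_n(B)$ to the operators on $K$, with $\psi_t(q)=1_K$. By Stinespring's theorem, $\psi_t$ is the compression to $K$ of a unital representation of $M_n(B)$. We can take this to be the amplification of a representation $\pi$ of $B$ on $H$, with $K\subseteq H^n$. The projection $E$ onto $K$ satisfies $E\le\pi(q)$, since $\psi_t(q)=1_K$.

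Now $(*)$ gives a representation of $rM_n(\widetilde B)r$ on $K$ with $rbr\mapsto\psi_t(b)$. Its restriction to $C$ is an endomorphism $\lambda_t$ of $C$. The path $t\mapsto\lambda_t$ is continuous on generators, and so is a homotopy. Since $\lambda_0$ is the identity and $\lambda_1(C)=\CC r$, the class $[r]$ generates $K_0(C)$.
\end{proof}

\begin{defn}
A pair $(A,B)$ is \emph{admissible} if $B$ is a host, $A\subseteq B$ is a unital inclusion, and the class in $V(B)$ of every projection over $A$ lies in $\sM$. An \emph{enlargement} of $(A,B)$ is an admissible pair $(A',B')$ such that $B\subseteq B'$ is an extension of hosts and $A\subseteq A'$.
\end{defn}

Admissibility can be checked in $K$-theory.

\begin{lemma}\label{criterion}
Let $B$ be a host and let $A\subseteq B$ be a unital inclusion. Suppose that $K_0(A)$ is generated by projections whose classes in $V(B)$ lie in $\sM$. Then $(A,B)$ is admissible.
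\end{lemma}

\begin{proof}
Let $p$ be a projection over $A$. There are direct sums $p_1,p_2$ of the given projections with $[p]=[p_2]-[p_1]$ in $K_0(A)$. So $p\oplus p_1\oplus1_k$ is equivalent to $p_2\oplus1_k$ for some $k$. The classes of $p_1\oplus1_k$ and $p_2\oplus1_k$ in $V(B)$ lie in $\sM$, which is difference closed. Hence so does the class of $p$.
\end{proof}

\begin{prop}\label{moves}
Let $(A,B)$ be admissible. Each of the following can be achieved in some enlargement $(A',B')$.
\begin{enumerate}
\item\label{mv.proj} Given $m\in\sM\setminus\{0\}$ and a projection $q\in B$ with $[q]\in\sN\setminus\{0\}$, there is a projection $r$ in some $M_n(A')$, of class $m$ in $V(B')$, with $r\le q\otimes1_n$.
\item\label{mv.equiv} Two given projections over $A$ with the same class in $V(B)$ are equivalent over $A'$.
\item\label{mv.full} A given nonzero positive element $x\in A$ is full in $A'$.
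\end{enumerate}
\end{prop}

\begin{proof}
\eqref{mv.proj}. As $\sN$ is simple, $n[q]=m+c$ for some $n$ and some nonzero $c\in\sN$. So $q\otimes1_n$ has a proper nonzero subprojection $r_0$ of class $m$. Put $B':=B\langle q\otimes1_n,q\otimes1_n\rangle$, and define $r$ and $A'$ as in Lemma~\ref{generic}. Then $r\le q\otimes1_n$, and $r$ is equivalent to $r_0$ over $B'$. Lemmas \ref{host}, \ref{generic} and~\ref{criterion} show that $(A',B')$ is an enlargement.

\eqref{mv.equiv}. We may assume that the projections $p,q$ are nonzero and lie in the same $M_n(A)$. By Lemmas \ref{hnn}, \ref{host} and~\ref{criterion}, the pair $(A\langle p,q\rangle,B\langle p,q\rangle)$ is an enlargement.

\eqref{mv.full}. Assume that $\|x\|=1$. Extending the host preserves admissibility. So by Proposition~\ref{pin} we may assume that $B$ contains a projection $q$ with $[q]\in\sN\setminus\{0\}$ and $qxq\ge\frac12q$. Apply \eqref{mv.proj} with $m=u$ to obtain $r\le q\otimes1_n$. Then apply \eqref{mv.equiv} to $1$ and $r$. We obtain an enlargement $(A',B')$ and a column $s=(s_1,\dots,s_n)$ over $A'$ with $s^*s=1$ and $ss^*=r$. Since $qs_i=s_i$ for each $i$,
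\[
\sum_is_i^*xs_i=\sum_is_i^*qxqs_i\ge\tfrac12\sum_is_i^*s_i=\tfrac12 .
\]
So the ideal of $A'$ generated by $x$ contains an invertible element.
\end{proof}

We can now prove our main result.

\begin{thm}[Realisation theorem]\label{main}
Let $\sM$ be a countable commutative monoid and let $u\in\sM$ be nonzero. The following are equivalent:
\begin{enumerate}
\item\label{main.alg} there is a simple separable unital $C^*$-algebra $A$ with $(V(A),[1])\cong(\sM,u)$; and
\item\label{main.mon} $\sM$ is conical and simple.
\end{enumerate}
\end{thm}

\begin{proof}
The implication \eqref{main.alg}$\Rightarrow$\eqref{main.mon} holds because every nonzero projection over a simple algebra is full.

Assume \eqref{main.mon}. Start from the admissible pair $(A_0,B_0):=(\CC p_u,p_uLp_u)$, and form successive enlargements $(A_k,B_k)$. For each $k$, choose a countable dense set $\Omega_k$ of positive elements of norm one in $A_k$. The $k$th pair sets us the following countably many tasks:
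\begin{itemize}
\item for each nonzero $m\in\sM$, produce a projection of class $m$;
\item for each pair of elements of $V(A_k)$ with the same image in $\sM$, make representing projections equivalent; and
\item for each $x\in\Omega_k$, make $(x-\frac12)_+$ full.
\end{itemize}
By Proposition~\ref{moves}, with $q=1$ in part \eqref{mv.proj}, each task can be carried out at any later stage. Once done it remains done. A diagonal enumeration therefore gives a sequence in which every task is eventually carried out. Put $A:=\varinjlim A_k$. This algebra is separable and unital.

The maps $V(A_k)\to\sM\subseteq V(B_k)$ are compatible, because extensions of hosts fix $\sM$. They induce a homomorphism $V(A)\to\sM$ with $[1]\mapsto u$. The first kind of task makes it surjective, and the second makes it injective.

Let $I$ be a nonzero closed ideal of $A$. As the $A_k$ increase and have dense union, $I$ contains a positive element $y$ of norm one from some $A_k$. Choose $x\in\Omega_k$ with $\|x-y\|<\frac12$. The image of $x$ in $A/I$ has norm less than $\frac12$, so $(x-\frac12)_+\in I$. This element is full, and hence $I=A$.
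\end{proof}

\section{The stably finite, infinite and nuclear cases.}\label{sec.cases}

In this section we apply Theorem~\ref{main} to ordered groups and to monoids with infinite elements, and then describe what is left open. By an ordered group we mean an abelian group $G$ with a submonoid $G^+$ such that $G^+\cap-G^+=\{0\}$ and $G^+-G^+=G$.

\begin{cor}\label{groups}
Let $(G,G^+)$ be a countable simple ordered group and let $u\in G^+$ be nonzero. There is a simple, separable, unital, stably finite $C^*$-algebra $A$, with cancellation of projections, such that
\[
(K_0(A),K_0(A)^+,[1])\cong(G,G^+,u).
\]
Moreover, every state of $(G,G^+,u)$ is induced by a tracial state of $A$.
\end{cor}

\begin{proof}
The monoid $\sM:=G^+$ is conical, simple and cancellative, and its Grothendieck group is $G$. So the algebra $A$ constructed in Theorem~\ref{main} satisfies the first assertion.

Let $s$ be a state. Every element of $\sN$ has a positive multiple in $\sM$, so $s$ extends to an additive map $\sN\to[0,\infty)$. In a II$_\infty$ factor, choose mutually orthogonal projections of trace $s(m)$, one for each vertex $m$. Projections of equal finite trace over this factor are equivalent, so our choice extends to a homomorphism on $L$. Thus every host has a tracial state inducing $s$ on $\sM$. Restrict such a trace from $B_k$ to $A_k$, and extend it to a state $\tau_k$ of $A$. Any weak$^*$ cluster point of $(\tau_k)$ is a trace inducing $s$.
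\end{proof}

The $C^*$-algebra of a finite, locally convex, cofinal $k$-graph is either stably finite or properly infinite \cite[Corollary~4.5]{PSS}. R{\o}rdam showed that simple $C^*$-algebras admit no such dichotomy \cite{Ro}. It can fail in the absence of nontrivial projections, and with any $K_0$-group.

\begin{cor}\label{infinite}
Let $G$ be a countable abelian group, let $g\in G$, and let $n\ge1$. There is a simple separable unital $C^*$-algebra $A$ with $(K_0(A),[1])\cong(G,g)$ such that
\begin{enumerate}
\item the only projections in $A$ are $0$ and $1$; and
\item $M_n(A)$ is finite and $M_{n+1}(A)$ is properly infinite.
\end{enumerate}
\end{cor}

\begin{proof}
Put $\sM:=\{0,1,\dots,n\}\sqcup G$. Define $\chi\colon\sM\to G$ to be $k\mapsto kg$ on the integers and the identity on $G$. If $x,y$ are integers whose sum is at most $n$, let $x+y$ be that sum. Otherwise put $x+y:=\chi(x)+\chi(y)\in G$. This is a conical monoid with Grothendieck group $G$. Every nonzero element has a multiple in $G$, and every element of $\sM$ lies below every element of $G$. So $\sM$ is simple.

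Apply Theorem~\ref{main} with $u=1$. The assertions hold because $u$ is not a sum of two nonzero elements, $nu+z=nu$ forces $z=0$, and $2(n+1)u\le(n+1)u$.
\end{proof}

\begin{example}
Table~\ref{examples} lists some simple conical monoids, together with the $K$-theory of the simple algebras that realise them. The first row covers every order on $\ZZ$, up to sign, and so includes the cones of \cite{EV,To}. In the third row $\Sigma$ is an arbitrary subset of $\ZZ$. In the fourth, $a$ and $b$ are distinct, and each counts as $1$ in any sum of nonzero elements.
\end{example}

\begin{table}[ht]
\caption{Some monoids realised by simple $C^*$-algebras.}\label{examples}
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$V(A)$&$K_0(A)$&$K_0(A)^+$\\ \hline
any submonoid $S\subseteq\NN$ with $\gcd S=1$&$\ZZ$&$S$\\ \hline
$\{0\}\cup(\QQ\cap[1,\infty))$&$\QQ$&$V(A)$\\ \hline
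$\{0\}\cup(\{1\}\times\Sigma)\cup(\{2,3,\dots\}\times\ZZ)$&$\ZZ^2$&$V(A)$\\ \hline
$\{0,a,b,2,3,\dots\}$&$\ZZ$&$\NN$\\ \hline
$\{0,1,\infty\}$ with $1+1=\infty$&$0$&$0$\\ \hline
\end{tabular}
\end{table}

\begin{remark}
The algebras of \cite{El96,Vi,EV,To} are nuclear, and ours are not. Two applications of Proposition~\ref{moves}\eqref{mv.equiv} with both projections equal to $1$ produce a copy of the full group algebra $C^*(\mathbb F_2)$, by Lemma~\ref{hnn}\eqref{hnn.inj}. So our algebras are not even exact. This is tied to the method: Lemmas \ref{positive} and~\ref{generic} both depend on being free to choose the unitaries that represent the generators. We do not know whether the algebra in Theorem~\ref{main} or Corollary~\ref{groups} can always be taken to be nuclear.
\end{remark}

\end{document}
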